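\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\res}{\mathsf{res}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}

\title{Near-Optimal Online Steiner Forest with Constant Recourse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online Steiner forest, pairs of points of a metric space arrive one at a time, and we must keep every pair connected by a cheap set of edges. Long, Mahabadi, Sarkar, and Tarnawski recently obtained a constant competitive ratio with $O(\log n)$ amortized edge changes per arrival, and asked whether a constant number of changes is enough. We show that it is enough even for near-optimal solutions. For every $\eps>0$ we give a deterministic $(1+\eps)$-competitive algorithm whose amortized recourse is polynomial in $1/\eps$ and depends on nothing else. The result holds in every metric space, with or without Steiner points. A polynomial dependence on $1/\eps$ is necessary. The algorithm does not run in polynomial time, which is unavoidable for this ratio unless $\mathrm{P}=\mathrm{NP}$.
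\end{abstract}

\section{Introduction}

The \textbf{Steiner tree} problem asks for a cheapest network that joins a given set of terminals. In its \textbf{online} version the terminals are revealed one by one. Imase and Waxman~\cite{IW} proved that the optimal competitive ratio is $\Theta(\log n)$ when edges can never be removed, and they began the study of algorithms that may revise a few edges. The number of revisions is called the \emph{recourse}.

For trees, a little recourse removes almost the whole cost of being online. Megow, Skutella, Verschae, and Wiese~\cite{MSVW} stay within a factor $1+\eps$ of the minimum spanning tree of the terminals, with amortized recourse depending only on $\eps$. Gu, Gupta, and Kumar~\cite{GGK} brought this recourse down to $O(1/\eps)$, and they also obtained a constant ratio with one swap per arrival.

In the \textbf{Steiner forest} problem the input consists of pairs of terminals, and only the two members of each pair have to be joined. The primal-dual method gives a $2$-approximation~\cite{AKR,GW}, and this factor was beaten only recently~\cite{AGHJM,GT}. Constant factors are also known for a greedy rule~\cite{GK15} and for local search~\cite{Gross}. The latter work was partly motivated by the hope of maintaining forests with low recourse.

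We study \textbf{online Steiner forest}. Without recourse its competitive ratio is $\Theta(\log n)$~\cite{IW,BC}. The first low-recourse algorithm is due to Long, Mahabadi, Sarkar, and Tarnawski~\cite{LMST}. It is $O(1)$-competitive and has amortized recourse $O(\log n)$. Compared with spanning trees, this leaves two gaps. The recourse grows with $n$, and removing this growth is the first open question of~\cite{LMST}. In addition, the ratio is a constant inherited from a particular offline algorithm, and cannot be tuned towards~$1$.

\subsection{Our Results}

We close both gaps with one algorithm.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1/2]$ there is a deterministic algorithm for online Steiner forest in arbitrary metric spaces whose solution always costs at most $1+\eps$ times the current optimum, and which makes at most $n\cdot\eps^{-O(1)}$ edge insertions and deletions during the first $n$ arrivals, for every $n$.
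\end{theorem}

The theorem holds in the model of~\cite{LMST}, where solutions use only the terminals revealed so far. It also holds when further points are available to both the algorithm and the optimum. In that setting, the best ratio with constant recourse that we know from the literature is $2+\eps$, even for trees.

Ratio $1+\eps$ requires amortized recourse $\Omega(1/\eps)$ already for spanning trees~\cite{MSVW}. The optimal amortized recourse for Steiner forest is therefore $(1/\eps)^{\Theta(1)}$. We do not optimize the exponent.

\begin{remark}
Theorem~\ref{thm:main} concerns information and stability, not running time. Our algorithm solves offline Steiner forest problems exactly, whereas the algorithm of~\cite{LMST} is efficient. Since Steiner tree is APX-hard~\cite{CC}, the theorem cannot hold for polynomial-time algorithms unless $\mathrm{P}=\mathrm{NP}$.
\end{remark}

\subsection{Related Work}

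The greedy algorithm for online Steiner forest was analyzed in~\cite{AAB}, and its competitive ratio was recently determined in~\cite{GHHJ}. For Steiner trees whose terminals may also leave, constant ratios with low recourse appear in~\cite{LOPSZ,GK14}. Maharjan, Bhattarai, Sharma, and Kulkarni~\cite{MBSK} achieve ratio $2+\eps$ there with constant worst-case recourse.

\paragraph{Sources of our tools.} We use the restricted Steiner trees of Borchers and Du~\cite{BD} and the prize-collecting clustering of Bateni, Hajiaghayi, and Marx~\cite{BHM}. Our preprocessing combines nested nets, as in cover trees~\cite{BKL}, with the device of paying for a merge of two components by the smaller of their widths~\cite{GK15,Gross}. The main geometric idea comes from harmonic analysis, where Jones~\cite{Jones} showed that a curve of finite length is nearly straight at most locations and scales. Our decomposition is modeled on the corona decompositions of David and Semmes~\cite{DS}; see Schul~\cite{Schul} for regular curves in metric spaces. We prove the version we need directly.

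\subsection{Technical Overview}

Suppose the optimum is about $B$ while $n$ demands arrive. We can afford to recompute the solution a constant number of times, and between recomputations we can afford to waste $\eps B$. Connecting new demands greedily may waste $\Theta(B\log n)$ in total, which is too much.

\paragraph{The Barrier.} It is tempting to recompute long edges often and short edges rarely. However, the scales interact. Many short demands placed along a route make that route cheap for a long demand. A single arrival can thus make it necessary to buy, or to drop, a large number of short edges. An algorithm aiming at a constant ratio may ignore moderate savings, or keep two competing routes. At ratio $1+\eps$ it can do neither, and we must show that such switches are rare.

\paragraph{Step 1: Freezing Edges.} We take an optimal solution, freeze the portions that are densely used by short demands, and shortcut the other portions. Few edges remain unfrozen, and we maintain them recursively. We discard the frozen edges only when keeping them costs noticeably more than starting again. If freezing reduces the number of edges by a factor $K$, we will start again only $(\log K/\eps)^{O(1)}$ times. For large $K$, the recourse then decreases geometrically along the recursion.

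\paragraph{Step 2: Bounding the Total Repair Cost.} We prove this bound by showing that each discarded solution could have been repaired, keeping its frozen edges, at a small average cost. In hindsight, the relevant terminals and frozen edges lie close to curves of bounded total length. We decompose these curves into nearly geodesic stretches, called \emph{ropes}, that contain all demands except a set of bounded total length. On a rope the problem is essentially one-dimensional. A stretch of rope that is requested for the first time is paid for, once. Over a stretch that was requested before, the old solution nearly always has an edge, and this edge can be bent through the new terminals at almost no cost.

\subsection{Outline}

Section~\ref{sec:prelim} fixes the model. Section~\ref{sec:cluster} gives two clustering procedures, one for the algorithm and one for the analysis. Section~\ref{sec:alg} presents the algorithm and analyzes it assuming a repair theorem, which is proved in Section~\ref{sec:repair}. Section~\ref{sec:concl} lists open problems.

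\section{Preliminaries}\label{sec:prelim}

All points lie in a metric space with distance $d$. An edge $e=uv$ has length $|e|=d(u,v)$, and the cost $c(F)$ of a set or multiset of edges is its total length. We say that $F$ \emph{serves} a pair of points if it contains a path between them. Logarithms are binary.

At time $t$ the algorithm receives a demand pair of distinct points and a finite set $V_t\supseteq V_{t-1}$ containing that pair, together with all distances in $V_t$. A point may occur in several pairs. The algorithm outputs an edge set on $V_t$ that serves all demands received so far. The minimum cost of such a set is $\OPT_t$. In~\cite{LMST}, $V_t$ is the set of terminals seen so far. Note that $\OPT_t$ can decrease when new points appear. We count only insertions, as they are at least as numerous as deletions.

\begin{observation}\label{ob:basic}
(a) Any set of vertices of a connected graph $F$ is the vertex set of a path of cost at most $2c(F)$. (b) Any $m$ pairs have an optimal solution with at most $4m$ edges.
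\end{observation}

For (a), shortcut a doubled spanning tree. For (b), take an optimal forest in which all vertices other than the terminals have degree at least three.

\begin{theorem}[\cite{BD}]\label{thm:BD}
Let $T$ be a tree in a metric space with leaf set $N$, and let $q\ge1$ be an integer. There is a collection of trees on vertices of $T$, of total cost at most $(1+1/q)c(T)$, such that each tree has at most $2^q$ leaves, all in $N$, and the leaf sets form a connected hypergraph on $N$.
\end{theorem}

Throughout, $1/\eps\ge8$ is a power of two and $\kappa=\eps/4$. It suffices to obtain ratio $1+O(\eps)$.

\section{Two Clustering Procedures}\label{sec:cluster}

\subsection{From Demands to Links}

A set of pairs is \emph{$\kappa$-spread} if it forms a forest and
\[
d(x,x')\ge\kappa\min\{|e|,|e'|\}
\]
whenever $x\ne x'$ are endpoints of pairs $e,e'$ in the set. We replace the demands by a spread set of pairs, which we call \emph{links}.

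\begin{lemma}\label{lem:links}
One can construct online $\kappa$-spread sets $E_1\subseteq E_2\subseteq\cdots$ such that $E_t$ consists of fewer than $2t$ pairs of current terminals, every solution for $E_t$ serves the current demands, and the optimum $\opt_t$ for $E_t$ on $V_t$ is at most $(1+\eps)\OPT_t$.
\end{lemma}
\begin{proof}
We keep sets $N_j$ for $j\in\mathbb Z$, initially empty. For a new demand $uv$ let $h=\lfloor\log(\eps\, d(u,v))\rfloor$. Start with $y=u$ and process the integers $j\le h$ in increasing order. If some $y'\in N_j$ has $d(y,y')\le2^j$, \emph{propose} the pair $yy'$ (unless $y'=y$) and set $y=y'$. Otherwise add $y$ to $N_j$. This is well defined, since $y$ does not move for very small $j$. Let $\hat u$ be the last value of $y$. Do the same for $v$, and propose $\hat u\hat v$. A proposed pair becomes a link if the earlier links do not serve it. Thus the links form a forest that serves the demands.

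We have $N_j\subseteq N_{j-1}$, and points of $N_j$ are more than $2^j$ apart. Also $d(u,\hat u)\le2^{h+1}$ and $d(v,\hat v)\le 2^{h+1}$, so $d(\hat u,\hat v)\le2d(u,v)<2^{h+2}/\eps$. Hence each proposed pair $e$ has both endpoints in some $N_j$ with $2^j\ge\kappa|e|$. This shows that the links are $\kappa$-spread.

Take an optimal solution for the demands. The \emph{width} of a component is the length of the longest demand it serves. While two components are at distance at most $\eps$ times the smaller of their widths, join them by a shortest edge. The sum of the widths starts at most $\OPT_t$ and drops by the smaller width each time, so we pay at most $\eps\OPT_t$. By induction over the procedure, each point of $N_j$ lies in a resulting component of width at least $2^j/\eps$, and $y$ never leaves the component in which it started. So all proposed pairs are served.
\end{proof}

\begin{lemma}\label{lem:count}
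Suppose a $\kappa$-spread set has a solution of cost at most $B$. Then its links of length at least $\lambda$ have at most $2B/(\kappa\lambda)$ endpoints, and there are at most that many such links. The links with length in $[\lambda,\lambda')$ have total length at most $(4B/\kappa)\lceil\log(\lambda'/\lambda)\rceil$.
\end{lemma}
\begin{proof}
From each of these endpoints the solution contains a path of length at least $\lambda$. The initial stretches of length $\kappa\lambda/2$ of these paths do not overlap. This bounds the number of endpoints, and a forest has no more edges than vertices. For the last claim, sum over dyadic ranges of lengths.
\end{proof}

\subsection{Prize-Collecting Clustering}

The next lemma is a form of the clustering of~\cite{BHM}. It is used only in the analysis, and we include its short proof.

\begin{lemma}\label{lem:pc}
Let $G_0$ be a multigraph in a finite metric space and let $0<\delta\le1$. There is a multigraph $G\supseteq G_0$ with $c(G)\le3c(G_0)/\delta$ such that the following holds. For every edge set $T$ there is a union $Q$ of components of $G_0$, with $c(Q)\le\delta\,c(T)$, such that any two vertices of $G_0-Q$ that are connected by $T$ are also connected by $G$.
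\end{lemma}
\begin{proof}
In the complete graph, contract each component of $G_0$ to a vertex whose budget is its cost divided by $\delta$. Other vertices have budget zero. A vertex is \emph{live} while it has budget left. Grow moats as in~\cite{GW}: every cluster with a live vertex raises its dual variable at unit rate, its live vertices pay for this in equal shares, and a tight edge between two clusters merges them. Continue until all budgets are spent. Call two vertices \emph{partners} if they share a cluster at some moment when both are live. Let $G_1$ be the union of the paths between partners in the forest of merging edges, and let $G=G_0\cup G_1$.

At any moment, contracting the clusters turns $G_1$ into a forest. A leaf of this forest separates two partners, so it contains a live vertex. The growing clusters therefore have average degree at most two. As all edges of $G_1$ are tight, $c(G_1)$ is at most twice the total budget.

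Let $Q$ consist of the vertices that paid only for moats crossed by $T$. By dual feasibility their budgets sum to at most $c(T)$. If $u\notin Q$, then at some moment when $u$ is live its cluster contains its entire $T$-component. For $u,v\notin Q$ in one $T$-component, the earlier of their two moments shows that they are partners.
\end{proof}

\section{Our Online Algorithm}\label{sec:alg}

We derive Theorem~\ref{thm:main} from a version in which the scale of the instance is known.

\begin{theorem}\label{thm:bounded}
Let $B$ and $m$ be given. Suppose that at most $m$ links arrive in batches, that they form a $\kappa$-spread set, and that their optimum $\opt_t$ never exceeds $B$. Then one can maintain a solution of cost at most $\opt_t+2\eps B$ with $m\cdot\eps^{-O(1)}$ insertions in total.
\end{theorem}

\subsection{Reducing to a Known Scale}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
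Apply Lemma~\ref{lem:links}. At time $t$, let $B$ be the least power of two that is at least $\max_{s\le t}\opt_s$. Observation~\ref{ob:basic}(a) gives $\opt_s\le2\opt_t$ for $s\le t$, so $B\le4\opt_t$. Tag each link with the value of $B$ at its arrival.

When a tag becomes at most $\eps B$, \emph{retire} the links with that tag: serve them from then on by a fixed optimal solution of their own. This solution costs at most the tag and has at most four edges per link. All retired links together cost at most $2\eps B$.

Serve the other links by Theorem~\ref{thm:bounded}, with $m$ equal to their number rounded up to a power of two. Restart whenever $B$ or $m$ changes. For a fixed $B$ the values of $m$ grow geometrically, and each link is unretired for at most $\log(1/\eps)$ values of $B$. Hence there are $n\cdot\eps^{-O(1)}$ insertions. The cost is at most $\opt_t+4\eps B\le(1+16\eps)(1+\eps)\OPT_t$.
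\end{proof}

\subsection{Constructing the Online Solution}

We turn to Theorem~\ref{thm:bounded}. Let $b$ be a large absolute constant, fixed in Section~\ref{sec:recourse}. Set $\lambda_0=\eps B/m$, and for $j\ge0$ set
\[
\eps_j=\frac{\eps}{2^{j+1}},\quad K_j=\eps_j^{-b},\quad \lambda_{j+1}=K_j\lambda_j,\quad m_j=\frac{8B}{\kappa\lambda_j},\quad\theta_j=\frac{\kappa\eps_j}{80},\quad\rho_j=\frac{\lambda_{j+1}}{\theta_j}.
\]
A link has \emph{level} $j$ if its length lies in $[\lambda_j,\lambda_{j+1})$. The levels are $0,\dots,J-1$, where $J$ is the first index with $\lambda_J>B$.

Each level $j$ holds a set $Y_j$ of \emph{frozen} edges, which changes only when the level is \emph{rebuilt}. It also holds the set $S_j$ of level-$j$ links that arrived after its last rebuild. Let $Z_j=Y_0\cup\dots\cup Y_{j-1}$, and define the \emph{residual optimum}
\[
\res_j=\min\bigl\{c(X):\ X\text{ on }V_t,\ |X|\le m_j,\ Z_j\cup X\text{ serves all current links of length}\ge\lambda_j\bigr\}.
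\]
By Lemma~\ref{lem:count} and Observation~\ref{ob:basic}(b) we have $\res_j\le\opt_t$. Also $\res_J=0$. Level $j$ is \emph{valid} if
\begin{equation}\label{eq:valid}
c(Y_j)+c(S_j)+\res_{j+1}\le\res_j+\eps_jB.
\end{equation}

\paragraph{The Algorithm.} At the first time step, rebuild all levels in increasing order. At each later step, add the new links to their sets $S_j$. If some level is invalid, take the lowest such level $j$ and rebuild the levels $j,j+1,\dots,J-1$ in this order. Output all sets $Y_j$ and $S_j$, together with the links shorter than $\lambda_0$.

\paragraph{Rebuilding Level $j$.} Write $Z=Z_j$, $\rho=\rho_j$ and $\theta=\theta_j$. Call a link \emph{medium} if its length is in $[\lambda_j,\rho)$, and \emph{long} if its length is at least $\rho$. Let $X$ attain $\res_j$, and let $T$ be a spanning forest of $Z\cup X$. The lower levels are valid, so summing~\eqref{eq:valid} gives
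\[
c(T)\le c(Z)+\res_j\le2B.
\]
Root each tree of $T$ and select a set $\Pi$ of \emph{portals} as follows.
\begin{enumerate}[itemsep=0pt]
\item Scan the vertices bottom-up. Select a vertex if the edges below it, excluding those below previously selected vertices, cost at least $\rho$.
\item Select the endpoints of the long links and of the edges of $T$ longer than $\rho$.
\item Close the selected set under lowest common ancestors.
\end{enumerate}
The last step at most doubles the set, so Lemma~\ref{lem:count} gives
\[
|\Pi|\le2\Bigl(\frac{2B}{\rho}+\frac{2B}{\kappa\rho}+\frac{4B}{\rho}\Bigr)\le\frac{5B}{\kappa\rho}.
\]

A \emph{piece} is either an edge of $T$ between two portals, or a component of $T-\Pi$ together with its edges to portals. The vertices of a piece that are not portals are \emph{inner}. Every piece contains at most two portals. A piece with an inner vertex costs at most $3\rho$ and has no edge longer than $\rho$. A piece with two portals is a \emph{segment}. There are at most $|\Pi|$ segments.

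The \emph{load} of a segment is the cost of its edges in $Z$, plus the total length of the current medium links with an endpoint among its inner vertices. The segment is \emph{light} if its load is less than $\theta\rho=\lambda_{j+1}$, and \emph{heavy} otherwise. We set $S_j=\emptyset$ and form $Y_j$ in three steps.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item Take all edges of $T\setminus Z$ that are not in light segments.
\item Add all medium links with an endpoint at an inner vertex of a light segment.
\item While some level-$j$ link is not served by $Z\cup Y_j$, add that link.
\end{enumerate}
For the analysis, let $X^\circ$ contain one edge for each light segment, joining its two portals.

\subsection{Feasibility and Approximation}

\begin{lemma}\label{lem:rebuild}
Right after level $j$ is rebuilt, all edges of $Y_j$ have length at most $\rho$, every heavy segment costs at most $3\rho$, and
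\begin{equation}\label{eq:rebuild}
c(Y_j)+c(X^\circ)\le\res_j+\eps_jB/8.
\end{equation}
Moreover, level $j$ is valid.
\end{lemma}
\begin{proof}
By induction on $j$, no edge of $Z$ is longer than $\rho$. So an edge of $T$ longer than $\rho$ is a segment of load zero. The first two claims follow.

Consider a link of length at least $\lambda_j$ that is not added in step (b). Its path in $T$ crosses each light segment from portal to portal or not at all. So after step (b), the set $Z\cup Y_j\cup X^\circ$ serves all links of length at least $\lambda_j$. Each edge added in step (c) then joins two components of $Z\cup Y_j$ that lie in one component of $Z\cup Y_j\cup X^\circ$. Hence step (c) adds at most $|X^\circ|$ edges, each shorter than $\theta\rho$.

The edge of $X^\circ$ for a light segment, together with the links added for that segment in step (b), costs at most the segment's edges outside $Z$ plus its load. Therefore
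\[
c(Y_j)+c(X^\circ)\le c(X)+2\theta\rho|\Pi|\le\res_j+10\theta B/\kappa,
\]
which is~\eqref{eq:rebuild}. Finally $|X^\circ|\le m_{j+1}$, so $\res_{j+1}\le c(X^\circ)$.
\end{proof}

A rebuild does not affect lower levels, so all levels are valid at the end of each time step. Every level-$j$ link is served by $Z_{j+1}$ or belongs to $S_j$, so the output is feasible. The links shorter than $\lambda_0$ cost at most $\eps B$. Summing~\eqref{eq:valid} over the levels bounds the rest by $\res_0+\eps B\le\opt_t+\eps B$, as required.

\subsection{Recourse}\label{sec:recourse}

The recourse bound rests on the following theorem, proved in Section~\ref{sec:repair}. The graphs $F_i$ in it need not be related to one another. The important point is that the last term in its bound does not depend on $M$.

\begin{theorem}[Repair]\label{thm:repair}
Let $\eta,\kappa\in(0,1/2]$ and $\rho>0$. Let $C$ be a connected graph of cost $L$ in a finite metric space, and call a point \emph{near} if it is within $3\rho$ of a vertex of $C$. Let $E_0\subseteq\dots\subseteq E_M$ be $\kappa$-spread sets of links of length at least $\rho$, with endpoints in $C$. For $0\le i<M$, let $F_i$ be a graph serving $E_i$. Then there are graphs $F_i'$ such that
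\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item every vertex of $F_i'$ is a vertex of $F_i$ or an endpoint of a link in $E_{i+1}$;
\item $F_i'$ serves $E_{i+1}$, and connects every two near vertices that $F_i$ connects;
\item $F'_i$ contains every edge of $F_i$ that has length at most $3\rho$ and two near endpoints;
\item $\displaystyle\sum_i\bigl(c(F_i')-c(F_i)\bigr)\le\eta\sum_i\bigl(c(F_i)+L\bigr)+(\eta\kappa)^{-O(1)}L$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:epochs}
There is an absolute constant $a$, independent of $b$, with the following property. Consider a time interval in which no level below $j$ is rebuilt after the first step. Then level $j$ is rebuilt at most $M_j:=(\log K_j/\eps_j)^a$ times in this interval.
\end{lemma}
\begin{proof}
Let $t_0<\dots<t_M$ be the times of the rebuilds. They all use the same set $Z=Z_j$. Let $G_0$ be the multigraph formed by $Z$, all medium links present at time $t_M$, and an optimal solution for all links present at time $t_M$. Let $G$ be given by Lemma~\ref{lem:pc} on $V_{t_M}$, with $\delta=\theta\eps_j/128$. By Lemma~\ref{lem:count}, and since $\kappa\ge\eps_j/2$,
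\[
L^*:=3B+c(G)\le B\cdot(\log K_j/\eps_j)^{O(1)}.
\]

\medskip\noindent\underline{The graphs to be repaired.} Fix $i<M$. Let $T$, $Y=Y_j$, $X^\circ$ and the segments be those of the rebuild at time $t_i$. Let $Q$ be the set that Lemma~\ref{lem:pc} assigns to $T$, so that $c(Q)\le2\delta B$. Call the vertices of $G_0-Q$ \emph{safe}. The safe vertices of any one tree of $T$ lie in one component of $G$. For each component $C$ of $G$, let $F_i^C$ consist of the following edges.
\begin{itemize}[itemsep=0pt]
\item For each tree of $T$ with a safe vertex in $C$, and each segment of that tree, take the edge joining the two portals of the segment.
\item For each component of $Q$ inside $C$, take a path through the endpoints of its links of length at least $\lambda_{j+1}$ present at time $t_i$, as in Observation~\ref{ob:basic}(a).
\end{itemize}
Both endpoints of a link lie in one component of $G_0$, and endpoints of long links are portals. So $F_i^C$ serves the long links in $C$ present at time $t_i$. Also $\sum_Cc(F_i^C)\le c(T)+2c(Q)\le3B$.

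Call an edge of $F_i^C$ \emph{free} if it represents a heavy segment with a safe vertex. A free edge has length at most $3\rho$. Its endpoints are within $3\rho$ of a vertex of $C$, and they are connected by $Z\cup Y$.

If a heavy segment has no safe vertex, its load comes from edges of $Q$, and each such edge loads at most two segments. So there are at most $2c(Q)/(\theta\rho)$ such segments, each of cost at most $3\rho$. The edges of the graphs $F_i^C$ that are not free therefore cost at most
\begin{equation}\label{eq:nonfree}
c(X^\circ)+6c(Q)/\theta+2c(Q)\le c(X^\circ)+\eps_jB/8.
\end{equation}

For each $C$, apply Theorem~\ref{thm:repair} with $\eta=\eps_jB/(4L^*)$ to the graphs $F_i^C$ and the long links in $C$ present at times $t_0,\dots,t_M$. Let $\Delta_i$ be the increase in cost for index $i$, summed over $C$. Then
\begin{equation}\label{eq:delta}
\sum_i\Delta_i\le M\eps_jB/4+(\eta\kappa)^{-O(1)}L^*.
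\end{equation}

\medskip\noindent\underline{A candidate for the next level.} Let $X'$ consist of the repaired graphs for index $i$ without the free edges, together with the links of length in $[\lambda_{j+1},\rho)$ that arrive during $(t_i,t_{i+1}]$. We claim that $Z\cup Y\cup X'$ serves every link of length at least $\lambda_{j+1}$ present at time $t_{i+1}$.

Omitting the free edges loses no connectivity. Long links are served by (ii), and new medium links are in $X'$. Consider an old medium link that is not in $Y$. If it lies in $Q$, its endpoints are near and connected in some $F_i^C$, so (ii) applies. Otherwise its endpoints are safe, lie in one tree of $T$, and are not inner vertices of light segments. If this tree has no portal, it is contained in $Z\cup Y$. If it has one, then $Z\cup Y$ joins each endpoint to a portal of the tree within distance $3\rho$. These two portals are near, and they are equal or connected in $F_i^C$. Again (ii) applies, and the claim follows.

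By (i), $X'$ lies on $V_{t_{i+1}}$ and has at most $|\Pi|+2B/(\kappa\lambda_{j+1})\le m_{j+1}$ vertices. A spanning forest of $X'$ thus shows that $\res_{j+1}\le c(X')$ just before the rebuild at time $t_{i+1}$.

\medskip\noindent\underline{Summing up.} Level $j$ was invalid at that moment. Let $\mu_i$ be the total length of the medium links arriving during $(t_i,t_{i+1}]$. By (iii), the repaired graphs contain all free edges, so~\eqref{eq:rebuild} and~\eqref{eq:nonfree} give
\[
\res_j(t_{i+1})+\eps_jB<c(Y)+c(S_j)+c(X')\le\res_j(t_i)+\eps_jB/4+\mu_i+\Delta_i.
\]
Sum over $i$, and use~\eqref{eq:delta}, $0\le\res_j\le B$ and $\sum_i\mu_i\le c(G_0)$. We get $M\eps_jB/2\le(\eta\kappa)^{-O(1)}L^*$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
We have $M_{j+1}=(2b\log(2/\eps_j)/\eps_j)^a$. Choose $b$ so large that this is at most $K_j/2$ whenever $\eps_j\le1/2$. By Lemma~\ref{lem:epochs}, level $j$ is rebuilt at most $M_0M_1\cdots M_j$ times. One rebuild, and the additions to $S_j$ before the next one, insert at most $2m_j$ edges at this level. Since $m_{j+1}=m_j/K_j$, the total number of insertions is at most
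\[
m+\sum_j2m_jM_0\cdots M_j\le m+2m_0M_0\sum_j2^{-j}=m\cdot\eps^{-O(1)}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:repair}}\label{sec:repair}

It suffices to prove (iv) with $O(\eta)$ in place of the first $\eta$. By decreasing both parameters, we may assume that $\kappa=\eta$ and that $1/\eta$ is a sufficiently large power of two. All hidden constants are absolute. Set
\[
\beta=\eta^4,\qquad\gamma=\eta^7,\qquad k=2^{1/\eta},\qquad\Lambda=k^2.
\]
Only the logarithms of $k$ and $\Lambda$ will enter the final bound.

We may assume that $E_M\neq\emptyset$. Embed the metric isometrically in a normed space, and fix a polygonal curve of length $\ell\in[\rho,2L]$ through all vertices of $C$. From now on, \emph{near} means within $3\rho$ of this curve, which only strengthens the theorem. We will use points of the curve as auxiliary vertices and remove them at the end.

\subsection{Marking the Curve}

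A \emph{scale} is a number $2^j\rho$ with $j\in\mathbb Z$. Cut the curve at finitely many \emph{division points} into \emph{steps} of length at most $\eta\rho/16$. A \emph{block} is a set of steps, and its diameter is that of their union.

We run two merging processes, each starting with the steps as blocks. For \emph{arc blocks}, a family is admissible if its members are consecutive along the curve. For \emph{set blocks}, every family is admissible. Each process has a stage for every scale $R\ge\eta\rho/16$, in increasing order. In stage $R$ it repeatedly merges an admissible family $\mathcal A$ that has $\diam(\bigcup\mathcal A)\le R$ and violates
\begin{equation}\label{eq:regular}
\sum_{A\in\mathcal A}\diam A\le(1+\gamma)\diam\Bigl(\bigcup\mathcal A\Bigr).
\end{equation}
The \emph{$R$-blocks} are those present when no such family is left. They have diameter at most $R$, and~\eqref{eq:regular} holds for each admissible family of them whose union has diameter at most $R$.

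A merge decreases the sum of the diameters by at least $\gamma$ times the diameter of the new block. So the diameters of all blocks that ever exist sum to $O(L/\gamma)$.

A \emph{mark} is a point of the curve with a positive \emph{size}. We create
\begin{itemize}[itemsep=0pt]
\item for each block that ever exists, a mark in that block whose size is its diameter;
\item marks of size $\rho$, at intervals of length $\rho$ along the curve;
\item for each scale $R\in[\rho,2\ell)$, a mark of size $R$ at each end of the curve.
\end{itemize}
The sizes sum to $O(L/\gamma)$. For a scale $R\ge\rho$ and any point $p$, define
\[
s_R(p)=\max\{S-\gamma\,d(p,x):\ \text{there is a mark of size }S\le R\text{ at }x\}.
\]
This will be the accuracy to which the curve resembles a line around $p$. The function $s_R$ is $\gamma$-Lipschitz, and $s_R(p)\ge\rho/2$ for near $p$. Considering the mark of a block gives the following.
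\begin{equation}\label{eq:small}
\text{An $R$-block with a point within distance $D$ of $p$ has diameter at most }2(s_R(p)+\gamma D).
\end{equation}

A point $z$ of the curve is \emph{rough} at a scale $R\in[\rho,2\ell)$ if some mark of size $S\in(\gamma R,R]$ lies within $2S/\gamma$ of $z$. Otherwise $z$ is \emph{smooth} at $R$. If $z$ is smooth at $R$, then $s_R(z)\le\gamma R$ and both ends of the curve are farther than $R$ from $z$. Every point of the curve is rough at the scale in $[\ell,2\ell)$.

\begin{lemma}\label{lem:packing}
For each scale $r\ge\rho$ not exceeding the diameter of the curve, let $X_r$ be a set of points of the curve at pairwise distances at least $\eta r$. Suppose each point of $X_r$ is within $4S/\gamma$ of a mark of some size $S\in[\gamma r,2\Lambda r]$. Then $\sum_rr|X_r|\le\eta^{-O(1)}L$.
\end{lemma}
\begin{proof}
We use only set blocks. Let $W(R)$ be the sum of the diameters of the $R$-blocks. It is nonincreasing in $R$ and at most $\ell$. Let $\mu(I)$ be the total size of the marks with size in the interval $I$.

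For a scale $\sigma\in[\gamma r,2\Lambda r]$, let $X_{r,\sigma}$ be the set of points of $X_r$ whose mark has size in $(\sigma/2,\sigma]$. Put $r'=\eta r/16$ and $R'=32\sigma/\gamma$. From each $x\in X_{r,\sigma}$, follow the curve until it first reaches distance $\eta r/4$ from $x$; this is possible in at least one direction. The $r'$-blocks meeting this subcurve have diameters summing to at least $\eta r/4$, and none of them is used for two points.

These blocks lie inside $R'$-blocks that meet a ball of radius $5\sigma/\gamma$ around one of the marks. Passing to these $R'$-blocks lowers the sum of diameters by at most $W(r')-W(R')$. The $R'$-blocks of diameter at most $R'/4$ that meet one ball have a union of diameter at most $R'$, so by~\eqref{eq:regular} they contribute at most $2R'$. Each larger $R'$-block has its own mark. Hence
\[
\frac{\eta r}{4}|X_{r,\sigma}|\le W(r')-W(R')+\frac{128}{\gamma}\,\mu\bigl((\sigma/2,\sigma]\bigr)+\mu\bigl((R'/4,R']\bigr).
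\]
Sum over $r$ with $\sigma/r$ fixed. The differences of $W$ sum to $O(L\log(\Lambda/(\gamma\eta)))=O(L/\eta)$, and the other terms sum to $O(L/\gamma^2)$. There are $O(1/\eta)$ values of $\sigma/r$.
\end{proof}

\subsection{Ropes}

A \emph{rope} is a pair $(z,R)$ such that $z$ is smooth at scale $R$. Given a rope, we write $s=s_R$ and let $U$ be the set of near points within $R/25$ of $z$.

An edge $e$ is \emph{fine} if some mark with size in $[|e|/100,|e|]$ lies within $2|e|$ of both its endpoints. This notion does not depend on a rope.

\begin{lemma}\label{lem:rope}
Every rope has a coordinate $f:U\to\mathbb R$ with the following properties.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item For $p,q\in U$ we have $\bigl|\,|f(p)-f(q)|-d(p,q)\,\bigr|=O(s(p)+\gamma\,d(p,q))$.
\item Let $p,q_1,\dots,q_n\in U$ with $f(q_1)\le\dots\le f(q_n)$. Let $w$ be the length of the smallest interval containing the coordinates of these $n+1$ points, and suppose $w\ge s(p)/\eta$. Then some walk from $q_1$ to $q_n$ visits $q_1,\dots,q_n$ in order, has division points as its other vertices, and consists of fine edges of total length at most $w$ and further edges of total length $O(\sum_is(q_i))$.
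\end{enumerate}
\end{lemma}
\begin{proof}
All blocks below are $R$-blocks.

\medskip\noindent\underline{One pass of the curve is nearly geodesic.} From a visit of the curve to $z$, go backward and forward to the first boundaries of arc blocks at distance at least $R/3$ from $z$. Call the block boundaries on this subcurve, including its ends, \emph{junctions}. By~\eqref{eq:small}, each block traversed has diameter at most $3\gamma R$. So their union has diameter at most $R$. For a junction $x$, let $f(x)$ be the sum of the diameters of the traversed blocks that precede it.

Let $x,x'$ be junctions, let $g=|f(x)-f(x')|$, and let $\Delta$ be the largest diameter of a block between them. We claim that
\begin{equation}\label{eq:geodesic}
(1-2\gamma)g-2\Delta\le d(x,x')\le g.
\end{equation}
The upper bound is the triangle inequality. By~\eqref{eq:regular}, the blocks between $x$ and $x'$ contain points $y,y'$, in this order, with $d(y,y')\ge(1-\gamma)g$. So the blocks before that of $y$ and after that of $y'$ have diameters summing to at most $\gamma g$. Then $d(x,y)+d(y',x')\le\gamma g+2\Delta$, which proves the claim. By~\eqref{eq:small}, $\Delta\le2(s(x)+\gamma g)$. Hence the estimate in (a) holds for junctions.

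\medskip\noindent\underline{Other passes stay close to this one.} Let $p$ be a point of the curve within $R/20$ of $z$. Let $x$ be a nearest junction, and let $h=d(p,x)\le R/20+3\gamma R$. Suppose that $h>10^4s(p)$. By~\eqref{eq:small}, every block with a point within $3h$ of $p$ has diameter at most $h/1000$.

Go from $x$ in both directions to the first junctions at which $f$ has changed by at least $1.5h$. They exist because $R/3-R/20-h\ge1.5h$. Let $A$ be the subcurve between them. It stays within $1.501h$ of $x$ and at least $0.999h$ away from $p$. By~\eqref{eq:geodesic}, $\diam A\ge2.99h$. Let $A'$ be a subcurve that starts at $p$ and ends on first reaching distance $h/2$ from $p$.

No set block meets both $A$ and $A'$. So the set blocks meeting $A\cup A'$ have diameters summing to at least $3.49h$. But they all lie within $1.502h$ of $x$, so their union has diameter at most $3.004h\le R$. This contradicts~\eqref{eq:regular}. Thus $h=O(s(p))$.

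For $p\in U$ we have $3\rho\le6s(p)$ and $3\rho\le6\gamma R$. It follows that $p$ is within $O(s(p))$ of a junction. Let $f(p)$ be the coordinate of such a junction. Since $s$ is $\gamma$-Lipschitz, (a) follows.

\medskip\noindent\underline{Walks.} The interval in (b) has junctions at both ends. By~\eqref{eq:small}, its blocks have diameter $O(s(p)+\gamma w)\le3w/100$. We subdivide it recursively, keeping the invariant that an interval of length $g$ has blocks of diameter at most $3g/100$. If all its blocks have diameter less than $g/100$, split it at a junction into two intervals of length at least $g/3$. Otherwise stop.

Consider a final interval, of length $g$. By~\eqref{eq:geodesic}, the edge joining its end junctions has length in $[g/2,g]$. The mark of its largest block shows that this edge is fine. Also, \eqref{eq:small} gives $g=O(s(x))$ for every junction $x$ of the interval. These edges form a path of length at most $w$. For each $i$, add a detour from the left end of the interval of $f(q_i)$ to $q_i$ and back; it has length $O(s(q_i))$. Discard what comes before $q_1$ and after $q_n$.
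\end{proof}

\paragraph{Assigning Links to Ropes.} For each $e\in E_M$ fix an endpoint $u_e$, and let $R_e$ be the least scale $R\ge|e|$ at which $u_e$ is rough. Call $e$ \emph{bad} if $R_e<\Lambda|e|$, and \emph{good} otherwise. For each scale $R$, choose a maximal subset of $\{u_e: e\text{ good},\ R_e=2R\}$ with pairwise distances at least $R/200$. Each chosen point $z$ gives a rope $(z,R)$. Assign each good link $e$ to a chosen rope $(z,R_e/2)$ with $d(z,u_e)\le R_e/400$. From now on we consider only the chosen ropes. A link of the rope $(z,R)$ has length at most $2R/\Lambda$, and both its endpoints are within $R/100$ of $z$.

\begin{lemma}\label{lem:assign}
The total length of the bad links and the sum of the scales of the ropes are both at most $\eta^{-O(1)}L$. If $p\ne p'$ are endpoints of links of one rope, then
\begin{equation}\label{eq:sep}
s(p)/\beta\le3\eta^2d(p,p')\qquad\text{and}\qquad\tfrac12d(p,p')\le|f(p)-f(p')|\le2d(p,p').
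\end{equation}
\end{lemma}
\begin{proof}
Let $r$ be a scale and $e$ a bad link with $r\le|e|<2r$. The mark that makes $u_e$ rough has size $S\in(\gamma|e|,2\Lambda r)$, and both endpoints of $e$ are within $3S/\gamma$ of it. The endpoints of all such links are $\eta r$-separated and at least as numerous as the links. So Lemma~\ref{lem:packing} bounds the bad links. It also applies to the centers of the ropes of scale $r$, since they are rough at scale $2r$.

Let $e$ be a link of the rope $(z,R)$, and let $r'<2|e|$ be the least scale that is at least $|e|$. The point $u_e$ is smooth at all scales from $r'$ to $R$. So a mark of size $S\in(\gamma r',R]$ is farther than $2S/\gamma$ from $u_e$, and hence farther than $S/\gamma$ from both endpoints of $e$. Thus $s\le2\gamma|e|$ at both endpoints.

Apply this to the shorter of the links at $p$ and $p'$, whose length is at most $d(p,p')/\eta$. As $s$ is $\gamma$-Lipschitz, we get $s(p)\le3\gamma\,d(p,p')/\eta$. This and Lemma~\ref{lem:rope}(a) give~\eqref{eq:sep}.
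\end{proof}

\subsection{Pulling a Solution onto the Ropes}

Fix $i$, write $F=F_i$, and let $N$ be the set of near vertices of $F$. Call the edges described in (iii) \emph{protected}. A \emph{scheme} consists of
\begin{itemize}[itemsep=0pt]
\item all protected edges;
\item trees on vertices of $F$, each with at most $k$ leaves, all of them in $N$;
\item \emph{threads}, which are walks between points of $N$ whose intermediate vertices are division points.
\end{itemize}
The \emph{parts} of a scheme are its protected edges, its trees, and the individual edges of its threads. The leaves of an edge are its endpoints. The \emph{nodes} are the points of $N$ and the intermediate vertices of the threads, where each occurrence of an intermediate vertex is a separate node. Each part connects the nodes that are its leaves. We require a scheme to connect, in this sense, every two points of $N$ that $F$ connects.

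The \emph{price} of a fine edge of a thread is its length. The price of any other part is $1+\eta$ times its cost. Let $\cS$ be a scheme of minimum price. The minimum exists because all edges join distinct points of a fixed finite set.

To bound it, take a spanning forest of the unprotected edges of $F$, repeatedly delete leaves outside $N$, split the forest at the points of $N$, and apply Theorem~\ref{thm:BD} to each resulting tree. With the protected edges, this gives a scheme of cost at most $(1+\eta)c(F)$. Hence
\begin{equation}\label{eq:scheme}
c(\cS)\le(1+\eta)^2c(F).
\end{equation}

We will show that $\cS$ follows all ropes closely. The proof replaces the top of a tree, chosen by the following region-growing argument.

\begin{lemma}\label{lem:cut}
Let $K$ be a tree with at most $k$ leaves, whose edges are regarded as line segments. Root it at a point $o$ that is not a leaf. For a point $x$ of $K$, let $D(x)$ be its distance from $o$, and $h(x)$ its distance to the nearest leaf below it, both measured in $K$. There is a set $\cX$, with exactly one point on each root-to-leaf path, such that
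\[
h(x)\le\tfrac\eta4D(x)\ \text{ for all }x\in\cX,\qquad\text{and}\qquad\sum_{x\in\cX}D(x)\le16\eta^{-2}c(K'),
\]
where $K'$ is the union of the paths from $o$ to $\cX$.
\end{lemma}
\begin{proof}
Call $x$ \emph{low} if $h(x)\le\frac\eta4D(x)$. Leaves are low and $o$ is not. Along a downward path, $h$ is continuous except for upward jumps just after branch points. So each downward path from a point that is not low has a first low point $x$, and $h(x)=\frac\eta4D(x)$ there.

Starting from $o$, treat each such first low point $x$ as follows. For $0\le r\le h(x)$, let $\nu(r)$ be the number of points at distance $r$ below $x$. It is nondecreasing and lies between $1$ and $k=2^{1/\eta}$. Put $\Delta=\eta h(x)$. Then $\nu(j\Delta)\le2\nu((j-1)\Delta)$ for some integer $1\le j\le1/\eta$. The portion of $K$ between these two distances below $x$ has length at least $\nu(j\Delta)\Delta/2$. Each point $y$ at distance $j\Delta$ below $x$ has $D(y)\le2D(x)=8\Delta/\eta^2$. So these values $D(y)$ sum to at most $16/\eta^2$ times the length of that portion.

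Put the low points $y$ into $\cX$, and repeat the procedure from the others. Depths grow by a factor of at least $1+\eta^2/4$ per round, so the procedure ends. The portions used do not overlap and are contained in $K'$.
\end{proof}

Fix a rope. A part is \emph{local} if all its leaves lie in $U$. Its \emph{range} is then the smallest interval containing the coordinates of its leaves.

\begin{lemma}\label{lem:tidy}
If $p\in U$ and $f(p)$ lies in the range of a local part $K$ of $\cS$, then some leaf of $K$ is within $s(p)/\beta$ of $p$.
\end{lemma}
\begin{proof}
Suppose not. Then every leaf $v$ has $s(v)\le2\beta\,d(p,v)$, and $|f(v)-f(p)|=(1\pm O(\beta))d(p,v)$ by Lemma~\ref{lem:rope}(a). So each leaf lies strictly to the left or to the right of $f(p)$, and both kinds occur. For a left leaf $v$ and a right leaf $v'$, the same lemma gives
\begin{equation}\label{eq:leftright}
d(v,v')\ge(1-O(\beta))\bigl(f(v')-f(v)\bigr)>(1-\eta^2)\bigl(d(p,v)+d(p,v')\bigr).
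\end{equation}
In particular $d(v,v')>s(p)/(2\beta)$. Since $3\rho\le6s(p)$, the part $K$ is not a protected edge. If it were a fine edge $vv'$, its mark would have size at most $R$ and lie within $4d(v,v')$ of $p$. This would give $s(p)\ge d(v,v')/200$, which is also impossible. So $K$ has price $(1+\eta)c(K)$.

Around each leaf $v$ take the closed ball of radius $(1-\eta^2)d(p,v)$ in the path metric of $K$. By~\eqref{eq:leftright}, the balls of left leaves are disjoint from those of right leaves. As $K$ is connected, some point $o$ of $K$ lies in no ball. Apply Lemma~\ref{lem:cut} with this root. Every leaf $v$ has $D(v)>(1-\eta^2)d(p,v)$. For $x\in\cX$, let $v_x$ be a nearest leaf below $x$. Then $D(v_x)\le(1+\eta/4)D(x)$, so
\[
\sum_{x\in\cX}s(v_x)=O(\beta)\sum_{x\in\cX}D(x)=O(\eta^2)\,c(K').
\]

Let $w$ be the length of the smallest interval containing $f(p)$ and all $f(v_x)$. We have $w\ge s(p)/(2\beta)\ge s(p)/\eta$. If all $v_x$ are on one side, then $w\le(1+O(\eta^2))D(v_x)$ for some $x$. Otherwise $w\le(1+O(\beta))d(v_x,v_{x'})$ for some $x,x'$, by~\eqref{eq:leftright}. The path between $x$ and $x'$ lies in $K'$, and $D(x),D(x')\le c(K')$. So in both cases
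\[
w\le\bigl(1+\eta/2+O(\eta^2)\bigr)c(K').
\]

Lemma~\ref{lem:rope}(b) now gives a walk through all $v_x$ of price less than $(1+\eta)c(K')$. If $K$ is an edge of a thread, the points $v_x$ are its two endpoints, and we splice the walk into the thread in its place. If $K$ is a tree, we cut the walk into threads at the points $v_x$, delete $K'$, and keep for each $x\in\cX$ the minimal subtree spanning the leaves below $x$. Either way the leaves of $K$ stay connected and the price drops, a contradiction.
\end{proof}

\subsection{Serving the New Links}

We now extend $\cS$ to serve $E_{i+1}$. First buy each bad link of $E_{i+1}\setminus E_i$ as an edge. The bad links of $E_i$ are already served.

Next consider a rope. Let $P$ be the set of endpoints of its links in $E_{i+1}$. By~\eqref{eq:sep}, their coordinates are distinct. The \emph{span} of a link is the interval between the coordinates of its endpoints. A \emph{gap} is an interval between two consecutive points of $f(P)$ that lies in the span of one of the rope's links in $E_{i+1}$. It suffices to connect the two points $p,p'\in P$ at the ends of each gap.

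The local parts partition the nodes in $U$ into \emph{local components}. The ranges of the parts of a local component have an interval as their union. A gap is \emph{bridged} if it lies in one such interval. We proceed as follows.
\begin{itemize}[itemsep=0pt]
\item For a bridged gap, join both $p$ and $p'$ to nodes of the bridging component by \emph{connectors}. By Lemma~\ref{lem:tidy}, they can be chosen with lengths at most $s(p)/\beta$ and $s(p')/\beta$.
\item For any other gap, buy the edge $pp'$. By~\eqref{eq:sep}, it costs at most twice the length of the gap.
\end{itemize}
Call the links of the rope that belong to $E_i$, and their endpoints, \emph{old}. We bound the cost in three groups.

\medskip\noindent\underline{Costs paid only once.} For a fixed rope $(z,R)$, a point belongs to $P$ without being old for at most one index $i$, and it then receives at most two connectors. Apply~\eqref{eq:sep} to consecutive endpoints of all links of the rope in $E_M$. This shows that these connectors cost $O(R)$ in total, over all $i$.

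A gap that lies in no old span has its interior disjoint from all old spans, and it is covered by old spans at every later index. So these gaps also have total length $O(R)$, over all $i$. By Lemma~\ref{lem:assign}, these connectors, the edges bought for these gaps, and the bad links cost $\eta^{-O(1)}L$ altogether.

\medskip\noindent\underline{Connectors at old points.} Consider a connector at an old point $p$, made for a gap with ends $p,p'$. Let $e$ be an old link at $p$. The component of $\cS$ containing $p$ costs at least $|e|$. The component at the other end of the connector has nodes within $3\eta^2d(p,p')$ of $p$ and of $p'$, so it costs at least $d(p,p')/2$. By~\eqref{eq:sep}, the connector has length at most $\eta$ times the cost of either component.

Collect these connectors over all ropes, and keep only a spanning forest of them on the components of $\cS$. This preserves connectivity. Root this forest and charge each connector to the component at its lower end. The total is at most $\eta\,c(\cS)$.

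\medskip\noindent\underline{Unbridged gaps inside old spans.} Call an old link \emph{broken} if its span contains an unbridged gap. Call a node in $U$ an \emph{exit} if it is a leaf of a part that is not local. The endpoints of a broken link lie in different local components but are connected by $\cS$. So the local component of each endpoint contains an exit.

Suppose two broken links $u_1v_1$ and $u_2v_2$ satisfy $f(u_1)<f(v_1)<f(u_2)<f(v_2)$. Let $x$ be an exit in the local component of $u_2$. If $f(x)\le f(u_1)$, this component bridges all gaps of the first link. If $f(x)\ge f(v_2)$, it bridges all gaps of the second. So $f(u_1)<f(x)<f(v_2)$, and Lemma~\ref{lem:rope}(a) gives $d(x,z)\le R/60$.

Let $\xi$ be the number of exits within $R/60$ of $z$. Pairing up consecutive spans, we see that at most $2\xi+1$ broken links can have pairwise disjoint spans. A maximal family of disjoint broken spans meets every broken span, and each span has length at most $4R/\Lambda$. Hence the gaps in question have total length $O((\xi+1)R/\Lambda)$.

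It remains to sum this over the ropes. Suppose a leaf $x$ of a part $K$ is counted in $\xi$ for the rope $(z,R)$. Then $K$ also has a leaf outside $U$, so $R\le50c(K)$. For each scale $R$, only $O(1)$ rope centers are within $R/60$ of $x$. Indeed, they all lie in the set $U$ of any one of them, and by Lemma~\ref{lem:rope}(a) their coordinates are at least $R/400$ apart in an interval of length $O(R)$. So each of the at most $k$ leaves of $K$ contributes $O(c(K))$ to $\sum\xi R$. By Lemma~\ref{lem:assign}, the total length over all ropes is
\[
O\Bigl(\frac{k\,c(\cS)+\eta^{-O(1)}L}{\Lambda}\Bigr)=O(\eta)\bigl(c(\cS)+L\bigr).
\]

\paragraph{Completing the Proof.} It remains to remove the auxiliary vertices. An intermediate node of a thread is incident only to that thread and to connectors, and every connector starts at an endpoint of a link. Replace each thread, together with the connectors at its intermediate nodes, by a walk with the same ends that visits the starting points of those connectors in order. This preserves connectivity among the remaining points. It costs at most the length of the thread plus twice the length of those connectors.

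Let $F'_i$ be the resulting graph. Properties (i)--(iii) hold by construction. By~\eqref{eq:scheme} and the three bounds above,
\[
\sum_i\bigl(c(F_i')-c(F_i)\bigr)\le O(\eta)\sum_i\bigl(c(F_i)+L\bigr)+\eta^{-O(1)}L.
\]
This proves Theorem~\ref{thm:repair}, and with it Theorem~\ref{thm:main}.\qed

\section{Conclusion}\label{sec:concl}

A Steiner forest can be kept within a factor $1+\eps$ of optimal under arrivals, with amortized recourse polynomial in $1/\eps$. Our proof leaves the following questions open.

\begin{question}
Can every polynomial-time $\alpha$-approximation for Steiner forest be turned into a polynomial-time $(\alpha+\eps)$-competitive algorithm with constant amortized recourse?
\end{question}

Our repairs are constructed in hindsight, and the algorithm matches their cost by exact optimization. Substituting an approximation algorithm would lose a factor $\alpha$ at every level.

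\begin{question}
Is amortized recourse $O(1/\eps)$ enough for ratio $1+\eps$, as it is for spanning trees?
\end{question}

\begin{question}
Does Theorem~\ref{thm:main} extend to higher connectivity requirements?
\end{question}

\end{document}
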